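\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bL}{\mathbb L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\fc}{\mathfrak c}
\newcommand{\msh}{\mu\mathit{sh}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\conv}{conv}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

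\title[HMS for local SYZ models]{Homological Mirror Symmetry for local SYZ models with arbitrary Newton polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Abouzaid--Sylvan and Gammage proved homological mirror symmetry for the hypersurfaces $x_0\cdots x_m=1+y_1+\dots+y_n$. We prove it for every nondegenerate system of equations $x_{a,0}\cdots x_{a,m_a}=f_a(y)$, with no condition on the number of equations or on their Newton polytopes. For conic bundles and their fibre products, this gives the homological form of the mirror construction of Abouzaid, Auroux and Katzarkov.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given Laurent polynomials $f_1,\dots,f_r$ in $n$ variables, and positive integers $m_1,\dots,m_r$ with sum $m$, consider the affine variety
\begin{equation}
X\equiv\Big\{(x,y)\in\bC^{m+r}\times(\bC^*)^n \Bigm| \prod_{i=0}^{m_a}x_{a,i}=f_a(y)\text{ for }1\le a\le r\Big\}.
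\end{equation}
We assume that the polynomials are \emph{nondegenerate}: for every $\xi\in\bR^n$, every subcollection of the initial forms $\mathrm{in}_\xi f_a$ has linearly independent differentials at its common zeros in $(\bC^*)^n$. This holds for generic coefficients, and makes $X$ smooth. We give $X$ its Stein structure. The forms $dx$ and $d\log y$, together with the defining equations, stably trivialise its cotangent bundle. This fixes signs and gradings in the wrapped Fukaya category $\cW(X)$, the grading being that of the residue volume form.

The mirror depends on a triangulation. Let $Q_a$ be the Newton polytope of $f_a$, and let $A_a\subset Q_a\cap\bZ^n$ be any subset containing its vertices. Choose a regular triangulation of the Cayley polytope whose vertices are the points
\[
\hat\alpha=(\alpha,e_a)\in\bZ^n\times\bZ^r,\qquad \alpha\in A_a .
\]
The cones on its simplices form a stacky fan $\Sigma$ with generators $\hat\alpha$, which defines a smooth toric Calabi--Yau stack $Y$. The last $r$ coordinates of the lattice define regular functions $w_1,\dots,w_r$ on $Y$, and we set
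\begin{equation}
\check X\equiv\Big\{w_a=1+\sum_{i=1}^{m_a}\rho_{a,i}\text{ for }1\le a\le r\Big\}\subset Y\times(\bC^*)^m_\rho .
\end{equation}

\begin{example}
For $r=1$ and $f=1+\sum y_j$, we have $Y=\bC^{n+1}$, and $(X,\check X)$ is the pair $(X_{m,n},X_{n,m})$ of \cite{AS}. For $r=m=1$, the space $X$ is the conic bundle $x_0x_1=f(y)$, and $\check X$ is the complement of $\{w=1\}$ in $Y$. For the two equations $x_{a,0}x_{a,1}=y-c_a$, the stack $Y$ is the resolved conifold.
\end{example}

When all $m_a=1$, these pairs were constructed by SYZ methods in \cite[Theorem 1.7 and Section 11]{AAK}. Homological mirror symmetry for $X_{m,n}$ is due to Abouzaid and Sylvan \cite[Theorem 1.1]{AS} and independently to Gammage \cite{Ga}, following special cases such as \cite{Po}. There are also results for surfaces \cite{HK,Pa}, for the conifold \cite{CPU}, and for multiplicative hypertoric varieties, where the $f_a$ are binomials \cite{GMW}.

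The closest work on more general polytopes is that of Fang, Sun and Zhou \cite{FSZ}. They take $r=m=1$, with $Y$ the canonical bundle of a toric Fano orbifold, and identify $\Coh(\check X)$ with a category of microlocal sheaves on a deformation retract of $X$. They leave the comparison with $\cW(X)$ open in general. Our main result has none of these restrictions:

\begin{thm}\label{thm:main}
For all nondegenerate $f_1,\dots,f_r$, all $m_a\ge1$, and every triangulation as above, there is an equivalence of $\bZ$-graded $\bC$-linear categories
\[
\Perf\cW(X)\cong D^b\Coh(\check X).
\]
\end{thm}

The decompositions used in \cite{AS,Ga,FSZ} are organised around one chamber of the tropical hypersurface which is adjacent to all of its vertices. For several equations such a chamber need not exist, as the three equations $x_{a,0}x_{a,1}=y-c_a$ show. We therefore do not compute a skeleton of $X$. Instead we consider the complement $X'$ of the $r$ hypersurfaces which cut out $X$, because it always has a simple skeleton. We then show that the category of a smooth principal divisor is recovered from that of its complement by inverting a natural transformation of the identity. Applying this $r$ times leads from $X'$ to $X$. Applying it $n$ more times leads to a torus, and this is what allows us to identify the transformations on the mirror side.

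\begin{rem}
The skeleton of $X'$ has the combinatorial form found in \cite{RSTZ}. Our computation of it uses the tropical localisation of \cite{Mi,Ab} and the adapted potentials of \cite{Zh}; see \cite{GS1,Ko,MSZ} for the very affine case. The gluing in Section \ref{sec:gluing} follows \cite{Ga}, and is a form of the blowup argument of \cite{AS}. The natural transformation is Tamarkin's \cite{Ta}. It plays the role of the symplectic cohomology class of a divisor, and its use here is related to the results on Kn\"orrer periodicity in \cite{Je,GJ}.
\end{rem}

\begin{rem}
Abouzaid and Sylvan also realise all skyscraper sheaves of $X_{n,m}$ on one immersed Lagrangian \cite[Theorem 1.2]{AS}. We do not prove an analogue of that statement for general $X$.
\end{rem}

\section{Homological Mirror Symmetry}

In this section we state two propositions and deduce Theorem \ref{thm:main} from them. They are proved in Sections \ref{sec:divisor} and \ref{sec:complement}.

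\subsection{A brief review of microlocal sheaves}\label{sec:review}

A \emph{potential} on a smooth affine variety is an exhausting strictly plurisubharmonic function which is definable in the o-minimal structure $\bR_{\exp}$. It has finitely many critical values. Two potentials are both eventually increasing along any definable curve going to infinity. By curve selection, their convex combinations therefore have no critical points outside a fixed compact set. Large sublevel sets of potentials thus lie in a single Liouville homotopy class, whose members we say \emph{represent} the variety.

A \emph{framing} is a stable complex trivialisation of the cotangent bundle. Its real span is a stable polarisation. A framing induces one on any subvariety cut out transversely by given functions. It can also be \emph{rescaled} by a unit $t$, by dividing one covector by $t$. Up to homotopy the choice of covector is irrelevant, and rescaling by $t$ and then by $t'$ is rescaling by $tt'$.

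Call a Weinstein domain \emph{admissible} if its skeleton $\fc$ has a Whitney stratification by isotropic submanifolds. We allow Morse--Bott zeros. A small perturbation makes any Weinstein domain real analytic with subanalytic skeleton, hence admissible \cite[Section 7]{GPS}. For a framed admissible domain $W$, let $\cC(W)=\msh_\fc(\fc)$ be the presentable category of microlocal sheaves of $\bC$-vector spaces on $\fc$. Given a map $W\to T^k$, the rank one local systems on $T^k$ act on $\cC(W)$ by tensor product. We call this action \emph{twisting}. We use the following results.

\begin{enumerate}
\item[(F1)] \emph{Invariance} \cite[Theorem 1.3 and its footnote]{NS}. A Liouville homotopy between framed admissible domains induces an equivalence of the categories $\cC$. We may thus write $\cC(Z)$ for a framed affine variety $Z$.
\item[(F2)] \emph{Comparison} \cite[Theorem 1.4]{GPS}. The compact objects of $\cC(Z)$ form the category $\Perf\cW(Z)^{op}$.
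\item[(F3)] \emph{K\"unneth formula} \cite{KL}. Microlocal sheaves on a product of open subsets of subanalytic isotropics form the tensor product of the categories of the factors, compatibly with restriction.
\item[(F4)] \emph{Doubling} \cite[Theorem 7.27]{NS}. Embed the contactisation of $W$ in $J^1B\subset S^*(B\times\bR)$, with normal bundle trivialised compatibly with the framing. Let $\fc^{\mathrm{dbl}}$ be the product, in a tubular neighbourhood, of $\fc$ with a small standard Legendrian unknot. Then microlocalisation along one sheet identifies the compactly supported sheaves on $B\times\bR$ whose microsupport at infinity lies in $\fc^{\mathrm{dbl}}$ with $\cC(W)$.
\end{enumerate}

The equivalence in (F1) is built from doubling, contact isotopies, nearby cycles and microlocalisation. Given a map $W\to T^k$, we can perform these operations on a base $B=T^k\times\bR^l$, using an embedding which lifts the map. Each of them commutes with tensoring by local systems on $B$. Hence the equivalences in (F1) and (F4) commute with twisting.

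Next, let $\cF$ be a sheaf on a product $B\times S^1$, and suppose that the covector $p$ dual to the circle is non-negative on its microsupport. Writing $T_c$ for rotation by $c$, there are natural maps \cite{Ta}
\begin{equation}\label{eq:tamarkin}
\tau_c\colon\cF\to T_{c*}\cF,\qquad c\ge0,
\end{equation}
which are compatible with addition in $c$. If $p$ vanishes on the microsupport, they are the parallel transport isomorphisms. The map $\tau_{2\pi}$ is a natural endomorphism of $\cF$.

Twisting acts on the degree zero Hochschild cohomology $HH^0$ of our categories. We say that an element has \emph{weight} $\gamma\in H_1(T^k)$ if each local system multiplies it by its holonomy along $\gamma$. We fix the sign convention so that the weight of $\tau_{2\pi}$ is the class of the positively oriented circle.

Finally, let $U$ be a non-empty open substack of one of the smooth connected stacks considered below. Then
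\begin{equation}\label{eq:HH}
HH^{<0}(\QCoh U)=0,\qquad HH^0(\QCoh U)=\cO(U).
\end{equation}
Indeed, these groups are the self-extensions of $\Delta_*\cO$. Since generic stabilisers are trivial, the twisted sectors only add torsion to $\Delta^*\Delta_*\cO$, and this does not contribute in degree zero.

\subsection{A choice of coefficients}

\begin{lem}
The framed Liouville homotopy class of $X$ depends only on the polytopes $Q_a$ and the integers $m_a$.
\end{lem}
\begin{proof}
The nondegenerate coefficient vectors form a Zariski open, hence connected, set. Write $g_a=\prod_i x_{a,i}$. An initial form of $g_a-f_a$ is either an initial form of $-f_a$, or contains the monomial $g_a$, whose variables occur in no other equation. The system $(g_a-f_a)$ is therefore nondegenerate as well.

The cone defining $\bC^{m+r}\times(\bC^*)^n$ lies in one cone of the normal fan of each $g_a-f_a$. So there is a smooth projective toric compactification of this space whose fan refines all these normal fans. The closures of the varieties $X$ are transverse to its strata \cite{Kh}. A family with such a simultaneous normal crossings compactification has constant Liouville homotopy class \cite[Section 4b]{Se}.
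\end{proof}

Translating $Q_a$ amounts to multiplying $x_{a,0}$ by a monomial. This changes neither $\check X$ nor the framed variety $X$, because the ambient and conormal covectors are rescaled by the same unit. Translate each $Q_a$ so that the vertex minimising a fixed generic linear form is the origin. The polytopes then lie in a common strictly convex cone. After a change of lattice basis, we may thus assume that
\begin{equation}\label{eq:normalise}
0\in A_a\subset\bZ_{\ge0}^n\quad\text{for all }a.
\end{equation}
Choose heights $h(\alpha)$, indexed by the disjoint union of the $A_a$, which induce the triangulation and are linearly independent over $\mathbb Q$. For $\beta$ large, we take $X$ to be the common zero set of
\begin{equation}\label{eq:F}
F_a=g_a+\sum_{\alpha\in A_a}e^{-\beta h(\alpha)}y^\alpha,\qquad 1\le a\le r.
\end{equation}
These coefficients are nondegenerate, because a non-zero polynomial in them has a unique dominant term as $\beta\to\infty$.

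\subsection{Reduction to two propositions}

Write $(t_1,\dots,t_{r+n})=(F_1,\dots,F_r,y_1,\dots,y_n)$ and $\check f_a=1+\sum_i\rho_{a,i}$. We introduce the pair
\begin{align*}
X'&\equiv\{t_1\cdots t_{r+n}\ne0\}\subset\bC^{m+r+n},\\
\check X'&\equiv\{s_aw_a=\check f_a\text{ for all }a\}\subset Y\times\bC^r_s\times(\bC^*)^m_\rho .
\end{align*}
The stack $\check X'$ is smooth and irreducible. We frame $X'$ by $(dx,dy)$, rescaled by all the $t_j$. We twist using the map $X'\to(\bC^*)^{r+n}$ given by the $t_j$, and write $[t_j]$ for the class of the $j$th circle.

\begin{prop}\label{prop:complement}
For $\beta$ large there is an equivalence $\cC(X')\cong\QCoh(\check X')$ with the following property. If $U\subset\check X'$ is a non-empty open substack such that $\QCoh(U)$ is preserved by twisting, and $1\le a\le r$, then every function on $U$ of weight $[t_a]$ is the product of $s_a$ with a rational function of $\rho$.
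\end{prop}

For the second statement, let $\bar Z$ be a framed smooth affine variety with a map $\pi\colon\bar Z\to(\bC^*)^k$. Let $t$ be a regular function which cuts out a smooth divisor $D$ transversely. Frame $Z=\bar Z\setminus D$ by rescaling by $t$, and frame $D\times\bC^*$ by the induced framing of $D$ and $d\log t$. On both spaces we twist using $(\pi,t)$.

\begin{prop}\label{prop:divisor}
There is an element $\kappa\in HH^0(\cC(Z))$ of weight $[t]$ such that $\cC(D\times\bC^*)$ is equivalent, compatibly with twisting, to the full subcategory of $\cC(Z)$ on which $\kappa$ is invertible.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $0\le j\le r+n$, consider
\[
V_j=\{t_1=\dots=t_j=0,\ t_{j+1}\cdots t_{r+n}\neq0\}\subset\bC^{m+r+n},
\]
with the framing induced by $(dx,dy)$ and rescaled by $t_{j+1},\dots,t_{r+n}$. By \eqref{eq:normalise}, the restrictions of the $f_a$ to coordinate subspaces are initial forms. Hence each $V_j$ is cut out transversely. We have $V_0=X'$ and $V_r=X$. The last variety $V_{r+n}$ is the torus on which each $g_a$ equals a non-zero constant. Its framing is the standard one, because the frames $dx_{a,i}$ and $d\log x_{a,i}$ differ by rescaling by these constants.

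Set $\cC_j=\cC(V_j\times(\bC^*)^j)$, calling the new coordinates $t_1,\dots,t_j$. We apply Proposition \ref{prop:divisor} to
\[
\bar Z=(V_{j-1}\cup V_j)\times(\bC^*)^{j-1},\qquad t=t_j,
\]
with $\pi$ given by the other $t_i$. This identifies $\cC_j$ with the subcategory of $\cC_{j-1}$ on which an element $\kappa_j$ of weight $[t_j]$ is invertible. By Proposition \ref{prop:complement} and \eqref{eq:HH}, it follows inductively that $\cC_j\cong\QCoh(U_j)$, where
\[
U_0=\check X',\qquad \kappa_j\in\cO(U_{j-1}),\qquad U_j=\{\kappa_j\ne0\}\subset U_{j-1}.
\]

The category $\cC_{r+n}$ consists of local systems on a torus. So $U_{r+n}$ is non-empty, and $\cO(U_{r+n})$ is a Laurent polynomial ring. The $\rho_{a,i}$ are algebraically independent units of this ring. Distinct monomials in $\rho$ are therefore distinct monomials of the ring, up to scalars. We conclude:
\begin{equation}\label{eq:monomial}
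\text{a Laurent polynomial in $\rho$ which is invertible on $U_{r+n}$ is a monomial.}
\end{equation}
Here monomials are allowed a non-zero coefficient.

Let $U^\circ=\{s_1\cdots s_r\ne0\}$. The map $w\colon Y\to\bC^r$ is flat, since locally the $w_a$ are products of disjoint sets of coordinates. It is surjective, since a maximal simplex has a vertex in each $A_a$. By base change, $\rho\colon U^\circ\to(\bC^*)^m$ is faithfully flat.

We claim that $U_a=\{s_1\cdots s_a\ne0\}$ for $a\le r$. If this holds for $a-1$, then $\kappa_a$ is regular on $U^\circ$. Proposition \ref{prop:complement} gives $\kappa_a=s_ak(\rho)$ for a rational function $k$, which is a Laurent polynomial by faithful flatness. Since $\kappa_a$ is invertible on $U_{r+n}$, so is $k$. By \eqref{eq:monomial} it is a monomial, which proves the claim. Using (F3), we obtain
\begin{equation}\label{eq:stabilised}
\cC(X)\otimes\Loc(T^r)\cong\QCoh(U^\circ).
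\end{equation}

It remains to remove the second factor. The monodromies of $T^r$, suitably oriented, are units $\kappa'_a\in\cO(U^\circ)$ of weight $[t_a]$. The same argument shows that $\kappa_a'$ is $s_a$ times a monomial in $\rho$. The left side of \eqref{eq:stabilised} is linear over the group ring $\bC[\bZ^r]$. By \eqref{eq:HH}, the connective cover of the Hochschild cochains is the discrete ring $\cO(U^\circ)$. So this linear structure is the one induced by the map $\kappa'\colon U^\circ\to(\bC^*)^r$. Base change to the identity gives
\[
\cC(X)\cong\QCoh\big(\kappa'^{-1}(1)\big),
\]
where the fibre is a priori derived.

The torus of $Y$ contains a subgroup $(\bC^*)^r$ which scales the $w_a$ independently. Its action identifies $U^\circ$ with $\check X\times(\bC^*)^r_s$, preserving $\rho$. Thus $\kappa'$ is smooth, and its fibre is the graph of a map from $\check X$ to $(\bC^*)^r$. This proves that $\cC(X)\cong\QCoh(\check X)$. Now take compact objects and apply (F2). As $\check X$ is smooth, its perfect complexes form $D^b\Coh(\check X)$, and duality identifies this category with its opposite.
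\end{proof}

\section{Localisation near a divisor}\label{sec:divisor}

This section proves Proposition \ref{prop:divisor}. The geometric input is a skeleton of $Z$ which contains a circle bundle over the skeleton of $D$, and which lies entirely on one side of it.

\subsection{A one-sided skeleton}

\begin{lem}\label{lem:one-sided}
The variety $Z$ is represented by an admissible domain $W$ containing a subdomain
\[
N=D_0\times\{|p|\le\epsilon/2\}\subset D_0\times T^*S^1
\]
with rounded corners and Liouville form $\lambda_D+p\,d\theta$. Here $D_0$ is an admissible domain representing $D$, and $\theta=\arg t$. The skeleton $\fc$ of $W$ meets $N\cap\{p\le0\}$ exactly in the skeleton $\fc_0$ of $N$.
\end{lem}
\begin{proof}
Let $\phi=\|z\|^2$ for an affine embedding of $\bar Z$. Along a semialgebraic curve going to infinity, the derivative of $\phi$ dominates that of $\log|t|$. By curve selection there is thus a constant $R$ such that all critical points of $\phi$, of $\phi|_D$, and of $\phi-\epsilon\log|t|$ for $0\le\epsilon\le1$, lie in $\{\phi<R\}$. We work in the compact set $K=\{\phi\le R+3\}$.

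A holomorphic retraction onto $D$, together with $t$, identifies a neighbourhood of $D\cap K$ with an open subset of $D\times\bC$. Let $\phi_D$ be the pullback of $\phi|_D$. Choose $\epsilon_0$ so small that the following hold on $K\cap\{|t|\le\epsilon_0\}$. First, $|\phi-\phi_D|+|t|^2<1/20$. Second, where $\phi\ge R$, no convex combination of $d\phi$ and $d\phi_D$ vanishes along the fibres of $t$.

For $\delta>0$ small, let $\phi'$ be the regularised maximum \cite[Section 3.2]{CE} of
\[
\phi_D+|t|^2-1/10\qquad\text{and}\qquad\phi+\delta\log|t|
\]
on $\{|t|\le\epsilon_0\}$, extended by the second function elsewhere. It is smooth and strictly plurisubharmonic on $K$, it is within $1/4$ of $\phi$, and it equals the first function near $D$. For $\epsilon$ much smaller still, set
\[
\psi_u=(1-u)\phi+u\phi'-\epsilon\log|t|,\qquad 0\le u\le1.
\]
The sets $\{\psi_u\le R+2\}$ are compact and lie in the interior of $K$.

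We check that no critical point in $K$ has $\psi_u\ge R+2$. Where $\phi\ge R$ and $|t|\le\epsilon_0$, the derivative along the fibres of $t$ is non-zero. Where $\phi\ge R$ and $|t|\ge\epsilon_0$, the function $\psi_u$ is $C^1$-close to $\phi$. Where $\phi<R$ and $\psi_u\ge R+2$, we have $|t|\le e^{-1/\epsilon}$, so the derivative of $\epsilon\log|t|$ dominates. Since $\psi_0$ is a potential, $W=\{\psi_1\le R+2\}$ represents $Z$.

On $\{|t|^2\le\epsilon\}$, the Liouville form of $W$ is $\lambda_D+p\,d\theta$ with $p=2|t|^2-\epsilon$. Let $D_0=\{\phi|_D\le R\}$. A trajectory leaving $N$ at a point with $p\le0$ stays in $\{p\le0\}$, where there are no further zeros, and so it leaves $W$. Thus $\fc$ misses the compact set $\partial N\cap\{p\le0\}$, and this property survives small perturbations. We make $W$ admissible by perturbing $D_0$, and then the handles attached to $N$, keeping the product form on $N$. The flow in $N$ preserves the sign of $p$, so the last assertion follows.
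\end{proof}

\subsection{The natural transformation}

\begin{proof}[Proof of Proposition \ref{prop:divisor}]
By Lemma \ref{lem:one-sided}, there is a smooth function $\tilde p$ on $W$ which equals $p$ near $\fc_0$ and is positive on $\fc\setminus\fc_0$. The form $\lambda-\tilde p\,d\theta$ equals $\lambda_D$ near $\fc_0$. Take $B'=T^k\times\bR^l$ with $l$ large. Using a partition of unity, we write this form as the pullback of the tautological form by a map $e\colon W\to T^*B'$ with the following properties:
\begin{enumerate}
\item its projection to $T^k$ is homotopic to $\arg\pi$;
\item near $\fc_0$, it factors through an embedding of $D_0$;
\item the map $(e,\theta,\tilde p)\colon W\to T^*(B'\times S^1)$ is an embedding.
\end{enumerate}

Near $\fc_0$, this embedding is a product, and so is the framing up to homotopy. Indeed, the framing of $\bar Z$ near $D$ is that of $D$ together with $dt$, and rescaling replaces $dt$ by $d\log t$. We may therefore choose the tubular neighbourhood in (F4) to be a product with $T^*S^1$ near $\fc_0$. On $\fc^{\mathrm{dbl}}$, the covector $p$ then agrees with $\tilde p$ near $\fc_0$, and is $C^0$-close to it elsewhere. For a small enough unknot, $p$ is non-negative on $\fc^{\mathrm{dbl}}$ and vanishes exactly over $\fc_0$.

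By (F4), the objects of $\cC(W)$ are thus sheaves to which \eqref{eq:tamarkin} applies. We define $\kappa=\tau_{2\pi}$, which has weight $[t]$.

If an object is supported on $\fc_0$, then $p$ vanishes on the microsupport of the corresponding sheaf $\cF$, so $\kappa$ is invertible. Conversely, suppose that $\kappa$ is invertible on $\cF$. It factors through $T_{c*}\cF$ for every $c\in[0,2\pi]$, so $\cF$ is a retract of each of its rotations. Its microsupport is therefore invariant under rotation. A rotation orbit on which $p\ne0$ is transverse to the contact distribution, and cannot lie in the stratified isotropic set $\fc^{\mathrm{dbl}}$. Hence the object is supported on $\fc_0$.

The objects supported on $\fc_0$ form the category $\cC(N)\cong\cC(D\times\bC^*)$, and this identification commutes with twisting.
\end{proof}

\section{Mirror symmetry for the complement}\label{sec:complement}

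We now prove Proposition \ref{prop:complement}. Write $M=\bC^{m+r}\times(\bC^*)^n$, so that $X'$ is the complement in $M$ of the zeros of the $F_a$.

\subsection{A tropical skeleton}

Let $E_a\subset\bZ^n\times\bZ^r$ consist of the points $(\alpha,0)$ for $\alpha\in A_a$, and of the point $\gamma_a=(0,e_a)$, to which we give height $0$. Let $E$ be the disjoint union of the $E_a$. The elements $b\in E_a$ are the exponents of the terms $z_b$ of $F_a$ in the variables $(y,g)$. For $\xi\in\bR^{n+r}$ and $b\in E_a$, put
\[
L_b(\xi)=\langle b,\xi\rangle-h(b),\qquad d_b(\xi)=\max_{b'\in E_a}L_{b'}(\xi)-L_b(\xi).
\]
A \emph{cell} is a subset of $E$ of the form $\tau=\{b\mid d_b(\xi)=0\}$. We write $\tau_a=\tau\cap E_a$.

The cells are exactly the sets obtained from the vertices of a possibly empty simplex of the triangulation by adding some of the $\gamma_a$, in such a way that each $\tau_a$ is non-empty. In particular, the vectors $(b,e_a)$ for $b\in\tau_a$ and $1\le a\le r$ are linearly independent. The polytopes $P_\tau=\sum_a\conv(\tau_a)$ subdivide $P=\sum_a\conv(E_a)$. Each $q\in P$ thus has a unique expression
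\[
q=\sum_{b\in\tau(q)}c_b(q)\,b,\qquad c_b>0,\qquad\sum_{b\in\tau(q)_a}c_b=1,
\]
in which $\tau(q)$ is a cell. We write $q=(p,I)\in\bR^n\times\bR^r$. The next lemma is proved in Appendix \ref{sec:appendix}.

\begin{lem}\label{lem:adapted}
There are constants $\delta>0$ and $0<\epsilon<1/2$, and a definable analytic function $G$ on $\bR^{n+r}$ whose Hessian is bounded above and below by positive constants, such that:
\begin{enumerate}
\item $d_b(\nabla G(q))\ge5\delta$ whenever $q\in P$ and $b\notin\tau(q)$;
\item $d_{\gamma_a}(\nabla G(q))\ge5\delta$ whenever $0\le I_a\le\epsilon$;
\item the relative interior of each $P_\tau$ contains a point $q_\tau$ such that, for each $a$, the numbers $L_b(\nabla G(q_\tau))$ with $b\in\tau_a$ are equal.
\end{enumerate}
\end{lem}

Give $M$ the toric K\"ahler structure \cite{Abr} with action coordinates $(p,I_{a,i})$ and symplectic potential
\[
\beta G(p,I)+\tfrac12\sum_{a,i} I_{a,i}(\log2I_{a,i}-1),
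\]
where $I_a$ is the mean of the $I_{a,i}$. Its K\"ahler potential and Liouville form are
\[
\phi=\beta\big(\langle q,\nabla G\rangle-G\big)+\tfrac12\sum I_{a,i},\qquad \lambda_M=p\,d\theta+\sum I_{a,i}\,d\arg x_{a,i},
\]
with $\theta=\arg y$. The functions $\zeta_{a,i}=\sqrt{2I_{a,i}}\,e^{\sqrt{-1}\arg x_{a,i}}$ identify $(M,\lambda_M)$ with $\bC^{m+r}\times T^*T^n$, with the radial form on the first factor.

The torus $T^m$ which fixes $y$ and the $g_a$ has moment map $\mu=(I_{a,i}-I_{a,0})$. Let $M_0=\mu^{-1}(0)$. From now on we write $\xi=\beta^{-1}(\log|y|,\log|g|)$, and evaluate $L_b$ and $d_b$ at $\xi$. Thus $|z_b|=e^{\beta L_b}$, where $L_{\gamma_a}=-\infty$ is allowed. On $M_0$ we have
\begin{equation}\label{eq:xi}
\xi=\nabla G(q)+\frac1{2\beta}\sum_a(m_a+1)\log(2I_a)\,\gamma_a .
\end{equation}
If $I_a\le\epsilon$, the $a$th correction term increases $d_{\gamma_a}$ and changes no other $d_b$. If $I_a\ge\epsilon$, it is $O(\beta^{-1}\log(2+|q|))$. So for $\beta$ large, the following hold on $M_0$:
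\begin{equation}\label{eq:gap}
d_{\gamma_a}\ge5\delta\ \text{ if }I_a\le\epsilon,\qquad d_b\ge4\delta\ \text{ if }q\in P\text{ and }b\notin\tau(q).
\end{equation}

Choose a cutoff function $\chi\colon\bR\to[0,1]$ equal to $1$ on $(-\infty,\delta]$ and to $0$ on $[2\delta,\infty)$. For $b\in E_a$, the function $\chi_b=\prod_{b'\in E_a}\chi(L_{b'}-L_b)$ is smooth on $M$. It equals $1$ where $d_b\le\delta$, and $0$ where $d_b\ge2\delta$. For $u\in[0,1]$, define
\[
F_a^u=\sum_{b\in E_a}(1-u+u\chi_b)z_b,\qquad \lambda_u=\lambda_M-\sum_ad\arg F_a^u .
\]
The form $\lambda_u$ is defined on $X'_u=\{\prod_aF_a^u\ne0\}$. Finally, set
\[
\bL=\big\{z\in M_0\bigm| q\in P,\text{ and for each $a$ the $z_b$ with $b\in\tau(q)_a$ have equal arguments}\big\}.
\]
This is a compact semianalytic set, with strata $\bL_\tau=\{\tau(q)=\tau\}$. By \eqref{eq:gap}, only the terms indexed by $\tau_a$ occur in $F^1_a$ near $\bL_\tau$. In particular $\bL\subset X'_1$.

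\begin{prop}\label{prop:skeleton}
For $\beta$ large there is a smooth family of Liouville domains $(W_u,\lambda_u)$, with $W_u\subset X'_u$, such that $W_0$ represents $X'$ and $W_1$ is an admissible Weinstein domain with skeleton $\bL$.
\end{prop}

The proof is given in Appendix \ref{sec:appendix}.

\subsection{The skeleton as a slice of a product}

Consider $\tilde M=M\times T^*T^r$, with the form $\tilde\lambda=\lambda_M+\sum\eta_a\,d\varphi_a$. Replace the coordinates $\eta_a$ and $\zeta_{a,0}$ by
\[
\ell_a=\eta_a-I_{a,0},\qquad\tilde\zeta_{a,0}=e^{\sqrt{-1}\varphi_a}\zeta_{a,0},
\]
and put $\tilde\zeta_{a,i}=\zeta_{a,i}$ for $i>0$. In these coordinates $\tilde M$ is the product of $T^*T^{n+r}$, with the form $p\,d\theta+\ell\,d\varphi$, and of the spaces $\bC^{m_a+1}$. It contains the conic Lagrangian $\Lambda=\Lambda_\Sigma\times\prod_aH_a$, where
\begin{align*}
\Lambda_\Sigma&=\bigcup_{\sigma\in\Sigma}\big\{(p,\ell)\in\sigma,\ \langle\hat\alpha,(\theta,\varphi)\rangle\in2\pi\bZ\text{ for all generators }\hat\alpha\text{ of }\sigma\big\},\\
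H_a&=\big\{|\tilde\zeta_{a,0}|=\dots=|\tilde\zeta_{a,m_a}|,\ \textstyle\prod_i\tilde\zeta_{a,i}\in\bR_{\ge0}\big\}.
\end{align*}
We polarise $\tilde M$ using these coordinates.

\begin{lem}\label{lem:slice}
For $\epsilon'$ small, $\cC(X')$ is equivalent, compatibly with twisting, to the category of microlocal sheaves on $\Lambda\cap\{|\eta_a-1|<\epsilon'\text{ for all }a\}$.
\end{lem}
\begin{proof}
Embed $W_1$ in $\tilde M$ by setting $\eta_a=1$ and $\varphi_a=-\arg F_a^1$. Then $\tilde\lambda$ restricts to $\lambda_1$. The point of $\bL$ with coefficients $c_b$ has $(p,\ell)=\sum c_\alpha\hat\alpha$ and $I_a=c_{\gamma_a}$. By the description of the cells, $\bL$ is thus identified with $\Lambda\cap\{\eta=1\}$.

Near $\bL$, consider the real functions $\vartheta_a=\varphi_a+\arg F_a^1$, normalised to vanish on $W_1$. They vanish on $\Lambda$. Indeed, near $\bL_\tau$ only the terms in $\tau_a$ occur in $F_a^1$, and these all have argument $-\varphi_a$ at nearby points of $\Lambda$.

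Each stratum of $\Lambda$ is Lagrangian in a submanifold defined by the vanishing of some of the vectors $\zeta_a$. Near that stratum the corresponding $g_a$ are cut off, so the functions $\vartheta$ are invariant under rotation of these vectors. Their Hamiltonian fields are therefore tangent to all strata of $\Lambda$. A smooth vector field which is tangent to all strata of a closed set preserves that set, so their flows preserve $\Lambda$.

We have $\{\eta_a,\vartheta_{a'}\}=\pm\delta_{aa'}$, and the $\eta_a$ commute. The flows of $\eta_1$ and $\vartheta_1$ split a neighbourhood of $\bL$ as the product of $\{\eta_1=1,\vartheta_1=0\}$ with an open subset of $T^*\bR$. Under this splitting, $\Lambda$ is a product with the zero section. The other $\eta_a$ commute with $\eta_1$ and $\vartheta_1$, so the same relations hold on the slice. Repeating the argument, we identify the germ of $(\tilde M,\Lambda)$ along $\bL$ with that of
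\[
(W_1\times T^*\bR^r,\ \bL\times\bR^r).
\]
The two Liouville forms agree on $W_1$ and vanish on $\Lambda$. They therefore differ by the differential of a function vanishing on $\Lambda$, and the Legendrian lifts are identified as well.

The framing induced on $W_1$ is that of $M$, with the covector $d\zeta_{a,0}$ multiplied by $e^{\sqrt{-1}\varphi_a}$. Up to homotopy this is rescaling by $F_a$, which is our framing of $X'$. The result now follows from Proposition \ref{prop:skeleton}, (F1) and (F3).
\end{proof}

\subsection{Gluing microlocal sheaves and coherent sheaves}\label{sec:gluing}

Both factors of $\Lambda$ have known mirrors. Let $R_a=\bC[\rho_{a,1}^{\pm1},\dots,\rho_{a,m_a}^{\pm1}]$.

\begin{enumerate}
\item[(F5)] (Kuwagaki \cite{Ku}; Gammage--Shende \cite[Section 7]{GS1}, \cite{GS2}.) The pushforward of $\msh_{\Lambda_\Sigma}$ to the support of $\Sigma$ is constructible with respect to the cones. Its sections over an open union of cones form $\IndCoh$ of the corresponding reduced closed union of orbits in $Y$. Restriction corresponds to $!$-pullback. Local systems correspond to quasi-coherent sheaves on the open torus, with monodromies corresponding to characters.
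\item[(F6)] (Nadler \cite[Corollary 1.8]{Na}, in the form recorded in \cite[Section 2]{Ga}.) The restriction functor $\msh(H_a)\to\msh(H_a\setminus0)$ is equivalent to the restriction of scalars $\Mod(R_a/\check f_a)\to\Mod(R_a)$.
\end{enumerate}

The algebraic form of the gluing is the following statement, for which compare \cite[Section 2]{Ga}. We drop the index $a$.

\begin{lem}\label{lem:algebra}
Let $S=R[w,s]/(sw-\check f)$. There is a $\bC[w]$-linear equivalence
\[
\Mod(S)\cong\cE\equiv\Mod(R[w])\times_{\Mod(R)}\Mod(R/\check f),
\]
in which the two functors to $\Mod(R)$ are reduction modulo $w$ and restriction of scalars.
\end{lem}
\begin{proof}
Since $S/w=(R/\check f)[s]$, there is a colimit-preserving functor $\Phi(K)=(K,K/w)$ from $\Mod(S)$ to $\cE$. The projection $(K,N)\mapsto K$ from $\cE$ is conservative and preserves colimits. It suffices to show that $\Phi(S)$ corepresents it, for $\Phi(S)$ is then a compact generator with endomorphism algebra $S$.

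The complex $\Hom(\Phi(S),(K,N))$ is the fibre product of
\[
\Hom_{R[w]}(S,K)\to\Hom_R(S/w,N)\leftarrow\Hom_{R/\check f}(S/w,N).
\]
Resolve $S$ over $R[w]$ by the generators $s^j$ and the relations $ws^{j+1}-\check fs^j$, for $j\ge0$. The first term becomes the fibre of the map $(k_j)\mapsto(wk_{j+1}-\check fk_j)$ on $\prod_jK$. The second is the fibre of $-\check f$ on $\prod_jN$, and the third is $\prod_jN$. The fibre product is thus the fibre of a map
\[
\prod_jK\to\prod_j\operatorname{fib}(K\to N).
\]
Multiplication by $w$ identifies $\operatorname{fib}(K\to N)$ with $K$. The map then takes the form $(k_j)\mapsto(k_{j+1}-\sigma k_j)$, where $\sigma$ is the lift of $\check f$ determined by its null-homotopy on $N$. The projection of the fibre to $k_0$ is therefore an isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:complement}]
By (F3), (F5) and (F6), the pushforward of $\msh_\Lambda$ to the fan $\Sigma\times\bR^r_{\ge0}$ is constructible with respect to the cones. On this fan we have $\eta_a=\ell_a+I_a$. The sets $\{|\eta_a-1|<\epsilon'\}$ and $\{\eta_a>0\}$, with the condition imposed for all $a$, meet the same cones, and rescaling is a stratified homotopy equivalence between them. By Lemma \ref{lem:slice}, $\cC(X')$ is thus the category of sections over
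\[
\bigcap_a\big(\{\ell_a>0\}\cup\{I_a>0\}\big).
\]
For $J\subset\{1,\dots,r\}$, let $Y_J\subset Y$ be defined by $w_a=0$ for $a\in J$. It is reduced, and corresponds to the cones on which these $\ell_a$ are positive. By descent, $\cC(X')$ is the limit of the categories
\[
\IndCoh(Y_J)\otimes\bigotimes_{a\in J'}\Mod(R_a)\otimes\bigotimes_{a\notin J'}\Mod(R_a/\check f_a)
\]
over the pairs $(J,J')$ with $J\cup J'=\{1,\dots,r\}$.

Tensoring with the dualising complex embeds $\QCoh(Y_J)$ in $\IndCoh(Y_J)$, and intertwines $*$-pullback with $!$-pullback. For $J=\emptyset$ it is an equivalence, since $Y$ is smooth. After restriction of scalars, each component of an object of the limit is pulled back from its component at $J=\emptyset$. So we may replace $\IndCoh$ by $\QCoh$ without changing the limit.

Since $w$ is flat, the resulting diagram is obtained by tensoring $\QCoh(Y)$, over $\bC[w_1,\dots,w_r]$, with the product of the $r$ diagrams of Lemma \ref{lem:algebra}. Tensoring with a compactly generated module category over a commutative ring preserves limits. Hence
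\[
\cC(X')\cong\QCoh(Y)\otimes_{\bC[w_1,\dots,w_r]}\bigotimes_a\Mod(S_a)\cong\QCoh(\check X').
\]

We now compute weights. The objects supported over $\ell=0$ form the category $\Loc(T^{n+r})\otimes\bigotimes_a\Mod(R_a)$. It corresponds to the dense open set
\[
\{w_1\cdots w_r\ne0\}\cong(\bC^*)^{n+r}\times(\bC^*)^m_\rho,
\]
on which twisting acts by translation of the first factor. The monodromy along the circle $\varphi_a$ is $w_a^{\pm1}$.

To determine the sign, note that $\ell_a\ge0$ on $\Lambda_\Sigma$. The transformation $\tau_{2\pi}$ for this circle therefore defines a regular function on $Y$, which restricts to the monodromy or its inverse. As $w_a^{-1}$ is not regular, the weight of $w_a$ is the positively oriented circle $\varphi_a$. This class is $-[t_a]$, because $\varphi_a=-\arg F^1_a$ on $W_1$. A function of weight $[t_a]$ is consequently $w_a^{-1}$ times a rational function of $\rho$. Since $s_a=\check f_aw_a^{-1}$, the proof is complete.
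\end{proof}

\appendix

\section{Computation of the skeleton}\label{sec:appendix}

This appendix proves Lemma \ref{lem:adapted} and Proposition \ref{prop:skeleton}.

\subsection{The adapted convex function}

\begin{proof}[Proof of Lemma \ref{lem:adapted}]
For each cell $\tau$, choose a point $\xi_\tau$ which defines it. Put
\[
l_\tau(q)=\langle\xi_\tau,q\rangle-\sum_a\max_{b\in E_a}L_b(\xi_\tau),\qquad G_0=\varepsilon\log\sum_\tau e^{l_\tau/\varepsilon}+\varepsilon|q|^2 .
\]
On $P$, the gradient of $G_0$ is within $O(\varepsilon)$ of the average of the $\xi_\tau$ with weights proportional to $e^{l_\tau/\varepsilon}$. For $q\in P$ we have
\[
l_{\tau'}(q)=\sum_{b\in\tau(q)}c_b(q)\big(h(b)-d_b(\xi_{\tau'})\big),
\]
so the cell $\tau(q)$ has maximal weight.

Let $b_a\in\tau(q)_a$ have the largest coefficient, which is at least $1/|E_a|$. The cells not containing $b_a$ have weights tending to zero with $\varepsilon$, uniformly in $q$. For $b\in E_a\setminus\tau(q)$, the affine function $L_{b_a}-L_b$ is non-negative at $\xi_{\tau'}$ for all the other cells $\tau'$, and is positive at $\xi_{\tau(q)}$. Thus $G_0$ satisfies (1), with some positive bound, once $\varepsilon$ is small.

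To obtain (2), set
\[
G=G_0+C\epsilon\sum_a\log(1+e^{-I_a/\epsilon}).
\]
Since $0\in A_a$, we have $d_{\gamma_a}(\nabla G)\ge-h(0)-\partial G/\partial I_a$. This gives (2) for $C$ large, independently of $\epsilon<1/2$. Now take $\epsilon$ small. Where $I_a\ge\sqrt\epsilon$, the $a$th new term has negligible gradient. On $P\cap\{I_a\le\sqrt\epsilon\}$, we already had $d_{\gamma_a}>0$ by (1) and continuity, so the new term only increases $d_{\gamma_a}$. Hence (1) persists, for a suitable $\delta$.

For (3), let $q$ minimise $G-\langle\xi_\tau,\cdot\rangle$ on $P_\tau$. The derivative of this function in the direction $b-b'$, for $b,b'\in\tau_a$, is $(L_b-L_{b'})(\nabla G)$. So the $L_{b'}(\nabla G(q))$ agree for $b'\in\tau(q)_a$, and they are maximal by (1). If some $b\in\tau_a$ did not lie in $\tau(q)$, then (1) would show that the function decreases in the direction $b-b'$, which points into $P_\tau$. Thus $\tau(q)=\tau$, and we take $q_\tau=q$.
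\end{proof}

\subsection{The Liouville homotopy}

Let $Z_u$ be the Liouville field of $\lambda_u$, and let $\psi_u=\phi-\sum_a\log|F^u_a|$. The function $\phi$ grows quadratically in $q$, while $\log|F_a^u|$ is bounded above by a multiple of $1+|q|$. So $\psi_u$ is exhausting on $X'_u$, uniformly in $u$, and $\psi_0$ is a potential with gradient $Z_0$.

On $M_0\cap X'_u$, define
\[
\nu_b=(1-u+u\chi_b)\frac{z_b}{F^u_a}\ \ (b\in E_a),\qquad K=\max_{b\in E}|\nu_b|,\qquad v=q-\sum_{b\in E}\nu_bb .
\]
The $\nu_b$ sum to $1$ over each $E_a$, so $K\ge1/|E|$. The largest term of $F_a^u$ is not cut off, so
\begin{equation}\label{eq:small}
|z_b/F_a^u|\le e^{-\beta d_b}K .
\end{equation}
Fix $\epsilon_1$ smaller than half of each $c_b(q_\tau)$ with $b\in\tau$. Call a point of $M_0\cap X_u'$ \emph{$\tau$-central} if $|q-q_\tau|\le\epsilon_1$ and
\[
d_b\le\delta/2\ \text{ and }\ |\nu_b-c_b(q_\tau)|\le\epsilon_1\quad\text{for }b\in\tau,\qquad d_b\ge3\delta\quad\text{for }b\notin\tau .
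\]
Call it \emph{central} if it is $\tau$-central for some cell $\tau$.

\begin{lem}\label{lem:central}
There is a constant $c>0$ such that, for all large $\beta$ and all $u$, we have $|v|\ge cK$ at every non-central point of $M_0\cap X'_u$.
\end{lem}
\begin{proof}
Otherwise there is a sequence of non-central points with $\beta\to\infty$ and $v=o(K)$. Pass to a subsequence along which each $d_b$ converges in $[0,\infty]$, and let $\tau$ be the set of $b$ with limit $0$. This is a cell, because a finite system of non-strict linear inequalities which can be solved with arbitrarily small error has a solution. By \eqref{eq:small},
\[
\sum_a\sum_{b\in\tau_a}\nu_b\,(b,e_a)=(q,1,\dots,1)+o(K).
\]
Linear independence gives $K=O(1+|q|)$. It follows that $q$ is at distance $o(1+|q|)$ from the affine span of $P_\tau$.

For $b,b'\in\tau_a$, Lemma \ref{lem:adapted}(3) gives $\langle b-b',\xi-\nabla G(q_\tau)\rangle=o(1)$. The $a$th correction term in \eqref{eq:xi} enters this expression only if $\gamma_a\in\tau$. In that case $I_a>\epsilon$ by \eqref{eq:gap}, so the term is $o(1+|q|)$. Hence the component of $\nabla G(q)-\nabla G(q_\tau)$ along $P_\tau$ is $o(1+|q|)$. The bounds on the Hessian of $G$ now give
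\[
|q-q_\tau|^2\le C\langle q-q_\tau,\nabla G(q)-\nabla G(q_\tau)\rangle=o\big((1+|q|)^2\big).
\]
Thus $q\to q_\tau$. Consequently $K$ is bounded, and $\nu_b\to c_b(q_\tau)$ for $b\in\tau$. For $b\notin\tau$, Lemma \ref{lem:adapted}(1) and \eqref{eq:xi} give $\liminf d_b\ge5\delta$. The points are eventually $\tau$-central, which is a contradiction.
\end{proof}

\begin{lem}\label{lem:gradient}
For $\beta$ large, $Z_u\psi_u>0$ at all non-central points of $M_0\cap X'_u$. Near a central point we have $Z_u=\nabla\psi_u$, and $v=0$ at any central zero of this field.
\end{lem}
\begin{proof}
At points of $M_0$ where all $x_{a,i}$ are non-zero,
\[
d\psi_u+\sqrt{-1}\,\lambda_u=\Theta-\Theta',\qquad \Theta=\langle v,d\log(y,g)\rangle,\qquad\Theta'=u\sum_a\sum_{b\in E_a}\frac{z_b}{F_a^u}\,d\chi_b .
\]
The form $\Theta$ has type $(1,0)$. So both $Z_u$ and $\nabla\psi_u$ differ by $O(|\Theta'|)$ from the metric dual of $\operatorname{Re}\Theta$. Up to a universal factor, $|\Theta|^2=\cH(v,\bar v)$, where
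\[
\cH=\beta\operatorname{Hess}G+\sum_a\frac{m_a+1}{2I_a}\,dI_a^2 .
\]
In particular $|\Theta|\ge c'\sqrt\beta\,|v|$.

The form $d\chi_b$ vanishes unless $\delta\le d_b\le2\delta$. It is a bounded combination of the forms $d(L_{b'}-L_b)$ with $d_{b'}\le2\delta$. By \eqref{eq:gap}, neither $b$ nor $b'$ can then be $\gamma_a$ with $I_a\le\epsilon$, so these forms have norm $O(\beta^{-1/2})$. Equation \eqref{eq:small} gives $|\Theta'|\le Ce^{-\beta\delta}K$. Lemma \ref{lem:central} now implies that $Z_u\psi_u\ge c''\beta K^2$ at non-central points.

Near a central point the $\chi_b$ are constant. Hence $Z_u=\nabla\psi_u$ there, and on $M_0$ its norm is at least a positive multiple of $|v|$. Both inequalities extend by continuity to the points of $M_0$ where some $x_{a,i}$ vanishes.
\end{proof}

\subsection{The stable manifolds}

\begin{proof}[Proof of Proposition \ref{prop:skeleton}]
Fix $\beta$ large. The form $\lambda_u$ is $T^m$-invariant, and its contraction with the generators of the action is $\mu$. Therefore $Z_u\mu=\mu$. Together with Lemma \ref{lem:gradient}, this shows that all zeros of $Z_u$ are central.

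At central points $q$ and $K$ are bounded. We may thus choose $R$ so that $\psi_u<R-1$ at all central points, and $\psi_1<R$ on $\bL$. Choose an integer $k$ such that $Z_u\psi_u>-2k$ on $\{\psi_u\le R\}$ for all $u$, and set
\[
W_u=\{\psi_u+C|\mu|^{2k}\le R\}.
\]
The derivative of the defining function along $Z_u$ is $Z_u\psi_u+2kC|\mu|^{2k}$. This is positive where $C|\mu|^{2k}\ge1$. At the remaining boundary points, $\psi_u\ge R-1$ and $|\mu|\le C^{-1/2k}$. For $C$ large we have $Z_u\psi_u>0$ there, by Lemma \ref{lem:gradient} and compactness. So the $W_u$ form a smooth family of Liouville domains. The domain $W_0$ contains all critical points of $\psi_0$, and hence represents $X'$.

From now on $u=1$. For $C'$ large, $\psi_1+C'|\mu|^2$ is a Lyapunov function for $Z_1$ on $W_1$. Near the zeros this holds because $Z_1=\nabla\psi_1$, and elsewhere it follows from Lemma \ref{lem:gradient} and $Z_1\mu=\mu$. The skeleton is therefore the union of the stable manifolds of the zeros.

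\emph{The set $\bL$ is invariant.} Let $M_\tau$ be the complex submanifold on which $x_{a,i}=0$ for all $i$ and all $a$ with $\gamma_a\notin\tau$. Choose $b_a\in\tau_a$. Along $\bL_\tau$ we have $\arg F_a^1=\arg z_{b_a}$, so
\[
\lambda_1|_{\bL_\tau}=\sum_a\sum_{b\in\tau_a}c_b\,d\arg(z_b/z_{b_a})=0 .
\]
Counting dimensions, $\bL_\tau$ is Lagrangian in $M_\tau$. If $\gamma_a\notin\tau$, then $g_a$ is cut off near $\bL_\tau$, and invariance under rotation of $x_{a,i}$ gives
\begin{equation}\label{eq:expand}
Z_1I_{a,i}=I_{a,i}.
\end{equation}
Thus $Z_1$ is tangent to $M_\tau$, and hence to $\bL_\tau$. The compact set $\bL$ is consequently invariant, and lies in the skeleton.

\emph{The zeros lie in $\bL$.} At a $\tau$-central zero we have $v=0$, and $\nu_b=0$ for $b\notin\tau$. By linear independence the remaining $\nu_b$ are real, and by the choice of $\epsilon_1$ they are positive. So the zero lies in $\bL_\tau$.

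\emph{Their stable manifolds lie in $\bL$.} The restriction of $\psi_1$ to $\bL_\tau$ depends only on $q\in P_\tau$. Its derivative in a direction $\dot q$ is $\cH(v,\dot q)$. At a zero, its second derivative is therefore
\[
\cH(\dot q,\dot q)-\sum_a\operatorname{Var}_a\cH(b,\dot q),
\]
where $\operatorname{Var}_a$ is the variance over $b\in\tau_a$ with respect to the weights $\nu_b$. Only coordinates $I_a>\epsilon$ vary along $P_\tau$ at this point, so the first term is comparable to $\beta|\dot q|^2$. The weights are bounded below, and $\dot q$ is a combination of differences of elements of the $\tau_a$. The sum of the variances is thus at least a positive multiple of
\[
\cH(\dot q,\dot q)^2/|\dot q|^2,
\]
which is comparable to $\beta^2|\dot q|^2$. For $\beta$ large, the second derivative is negative. The zero thus lies on a torus of zeros, which is a Morse--Bott maximum of $\psi_1|_{\bL_\tau}$.

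The linearisation of $Z_1=\nabla\psi_1$ is self-adjoint, and preserves $T\bL_\tau$ and $TM_\tau$. It therefore preserves the orthogonal complement $JT\bL_\tau$ of the former in the latter. It is positive on this complement, because $\psi_1$ is strictly plurisubharmonic and its Hessian is non-positive on $T\bL_\tau$. By \eqref{eq:expand}, it is also positive on the normal space of $M_\tau$.

So the torus is a Morse--Bott manifold of zeros in $W_1$, and its local stable manifold is open in $\bL_\tau$. By invariance, its whole stable manifold lies in $\bL$. Hence $W_1$ is Weinstein with skeleton $\bL$. It is admissible because $\bL$ is semianalytic and isotropic.
\end{proof}

\end{document}
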